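\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Counting roots and orbits of Coxeter groups]{Counting roots and orbits\\ of Coxeter groups in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the orbit counting problem for Coxeter groups acting by orthogonal reflections, with no restriction on the signature of the invariant form. For every irreducible system of indefinite type and rank at least three, the number of group elements of norm at most $T$ is asymptotic to $cT^\delta$. The number of roots of height at most $T$ is asymptotic to $cT^\delta$, $cT\log T$ or $cT$, and we determine which case occurs. This applies to the real roots of symmetrizable Kac--Moody algebras and of wild quivers. Such formulas were previously available in Lorentzian signature and under hypotheses of Anosov type.

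We deduce them from the uniqueness of an invariant Radon measure on the filling isotropic vectors. Its proof adapts the insertion argument that Choi and Kim developed for measured laminations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a finite set and let $V=\R^S$, with basis $\{\alpha_s\}_{s\in S}$. Let $B$ be a symmetric bilinear form on $V$ such that $B(\alpha_s,\alpha_s)=1$ and
$$
B(\alpha_s,\alpha_t)\in\{-\cos(\pi/m):m=2,3,\dots\}\cup(-\infty,-1]\quad\text{for } s\ne t.
$$
The $B$-orthogonal reflections in the vectors $\alpha_s$ generate a discrete subgroup $W<\operatorname{GL}(V)$. It is a Coxeter group, and every finitely generated Coxeter group arises in this way. The elements of $\Phi:=\bigcup_sW\alpha_s$ are the \emph{roots}. Those with non-negative coordinates form the set $\Phi^+$, and the \emph{height} of a root is the sum of its coordinates. Up to the lengths of roots, this framework contains the real roots of all symmetrizable Kac--Moody algebras \cite{Kac90}.

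We regard $S$ as a graph, joining $s\neq t$ when $B(\alpha_s,\alpha_t)\ne0$. A connected subset $J\subset S$ is \emph{affine} if $B$ is positive semidefinite and degenerate on $V_J:=\R^J$. If $B$ is positive semidefinite or $|S|\le2$, then $W$ is virtually abelian and its roots can be listed. We therefore assume throughout that
$$
S\text{ is connected},\qquad |S|\ge3,\qquad B\text{ is indefinite}.
$$
The form is allowed to be degenerate. The problem we study is to find the asymptotic number of roots, or of elements of $W$, in a large ball.

\subsection{Counting in Lorentzian signature: rank one}

When $B$ has signature $(|S|-1,1)$, the group $W$ is a geometrically finite Kleinian group. Lattice points for such groups were counted by Lax--Phillips \cite{LP} and Roblin \cite{Rob}, and linear orbits by Kontorovich--Oh \cite{KO} and Oh--Shah \cite{OS13}. The best known case is the Apollonian group, where $|S|=4$ and $B(\alpha_s,\alpha_t)=-1$ for $s\ne t$.

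\begin{theorem}[\cite{KO}]
In a bounded Apollonian packing, the number of circles of curvature at most $T$ is asymptotic to $cT^\delta$, where $c>0$ and $\delta=1.305\ldots$
\end{theorem}

For orbits of spacelike vectors, such as roots, cusps can produce an extra logarithm \cite{OS14}. All these results rest on the spectral theory or the geodesic flow of a hyperbolic orbifold.

\subsection{Counting in arbitrary signature: higher rank}

In general $B$ has signature $(p,q)$ with $q\geq2$, and reflection groups are a basic source of Zariski dense subgroups of $\operatorname O(p,q)$ of infinite covolume \cite{BH}. For an arbitrary group of this kind, the work of Quint \cite{Qui} gives a growth exponent but no asymptotic formula.

Asymptotic formulas are known for Anosov subgroups, by Sambarino \cite{Sam}, Carvajales \cite{Car} and Edwards--Lee--Oh \cite{ELO}. See \cite{BCZZ} for counting results on relatively Anosov subgroups. They are also known in rank-one Hilbert geometries with finite Bowen--Margulis measure, and this finiteness has been established for convex cocompact actions and for certain geometrically finite ones (\cite{Bla}, \cite{BZ}).

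These hypotheses are restrictive for reflection groups. One affine subset of $S$, or two commuting infinite standard subgroups, already rules out convex cocompactness \cite{DGKLM}. For general $W$, the limit directions of roots were described by Hohlweg--Labb\'e--Ripoll \cite{HLR} and Dyer--Hohlweg--Ripoll \cite{DHR}. To our knowledge, even the order of magnitude of the counting functions was not known.

\subsection{Main statements}

\begin{theorem}[Group elements and orbits]\label{thm:orbits}
There exists $0<\delta<\infty$ with the following properties.
\begin{enumerate}
\item For each norm on $\End(V)$ there is $c>0$ such that
$$\#\{w\in W:\|w\|\le T\}\sim cT^\delta.$$
\item Let $v_0\in V$ be such that the numbers $B(v_0,\alpha_s)$ are non-positive and not all zero. For each norm on $V$ there is $c>0$ such that
$$\#\{v\in Wv_0:\|v\|\le T\}\sim cT^\delta.$$
\end{enumerate}
\end{theorem}

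Part (2) covers the orbit of any positive imaginary root. For real roots, there are three possibilities.

\begin{theorem}[Roots]\label{thm:roots}
For each norm on $V$ there is $c>0$ such that
$$
\#\{\beta\in\Phi^+:\|\beta\|\le T\}\sim
\begin{cases}
cT^\delta&\text{if $\delta>1$ or $S$ has no affine subset},\\
cT\log T&\text{if $\delta=1$ and $S$ has an affine subset},\\
cT&\text{if $\delta<1$ and $S$ has an affine subset}.
\end{cases}
$$
If some affine subset has at least three elements, then $\delta>1$.
\end{theorem}

The proof allows each $W$-orbit of roots to be rescaled by its own constant. The theorem thus counts by height the real roots of every indecomposable symmetrizable Kac--Moody algebra of indefinite type and rank at least three. By Kac's theorem \cite{Kac80}, it also applies to each connected wild quiver without loops on at least three vertices. There it counts the dimension vectors that carry exactly one indecomposable complex representation.

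\begin{example}
Let $S$ be a path with seven vertices, with $B(\alpha_s,\alpha_t)=-1$ on its edges. Then $B$ has signature $(5,2)$. The first three and the last three vertices generate commuting subgroups, each containing a free group of rank two. Hence $W$ is neither Anosov nor relatively Anosov.
\end{example}

Both theorems come from a measure classification. Call $\xi\in V$ \emph{filling} if all coordinates of $w\xi$ are positive for all $w\in W$, and set
$$
\Lambda:=\{\xi\in V:\xi\text{ is filling and }B(\xi,\xi)=0\}.
$$

\begin{theorem}[Unique ergodicity]\label{thm:unique}
Up to a constant multiple, there is exactly one nonzero $W$-invariant Radon measure $\mu$ on $V$ that is carried by $\Lambda$. It satisfies $\mu(tE)=t^\delta\mu(E)$ for all $t>0$.
\end{theorem}

This is an analogue of the theorem of Lindenstrauss--Mirzakhani \cite{LM} and Hamenst\"adt \cite{Ham} on the Thurston measure. We write $\mathsf D_x$ for the Dirac measure at $x$. Convergence of measures is tested against compactly supported continuous functions.

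\begin{theorem}[Equidistribution]\label{thm:equi}
Let $Y$ be an orbit as in Theorem \ref{thm:orbits}(2), or let $Y=\Phi^+$ in the first case of Theorem \ref{thm:roots}. Then $T^{-\delta}\sum_{v\in Y}\mathsf D_{v/T}$ converges to a positive multiple of $\mu$.
\end{theorem}

We obtain no error terms, and we do not treat non-symmetrizable Cartan matrices.

\subsection{On the proof}

As in Mirzakhani's count of simple closed geodesics \cite{Mir}, we identify the limits of rescaled counting measures through their invariance.

The classification uses the idea of Choi and Kim \cite{CK25}, which they extended to certain higher-rank subgroups in \cite{CK26}. They insert a group element far along a ray, by a map of bounded multiplicity that preserves any invariant measure on each of its pieces. A first insertion shows that almost every ray follows translates of a chosen axis for arbitrarily long times. If the axis is \emph{squeezing}, a second insertion approximates a dilation, and so the measure is quasi-invariant under scaling. The use of such quasi-invariance goes back to \cite{ANSS}. The argument needs no global hyperbolicity, which is why it suits Coxeter groups. We show that suitable products of two reflections are squeezing in a linear sense.

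The method of \cite{CK25} assumes that the measure is recurrent. Our main new ingredient, a \emph{cutting inequality} (Proposition \ref{prop:cut}), removes this assumption. It bounds the mass of a fundamental domain for pairs of vectors by the masses of two bounded sets, for arbitrary invariant measures. It also gives the lower bound on growth and prevents escape of mass.

The upper bound on growth follows the extension argument of Yang \cite{Yan}, and the comparison with standard subgroups follows an argument of Dal'bo--Otal--Peign\'e \cite{DOP}.

\subsection{Organization}

Section \ref{sec:cone} treats the invariant cone, and Section \ref{sec:squeeze} constructs squeezing elements. The cutting inequality and the growth estimates are in Section \ref{sec:growth}. We prove Theorem \ref{thm:unique} in Section \ref{sec:rigid}. Orbits are counted in Section \ref{sec:equi} and roots in Section \ref{sec:roots}.

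\section{The imaginary cone}\label{sec:cone}

Put $\ip xy:=-B(x,y)$, and let $\Rad$ be the radical of $B$. The reflection in a root $\beta$ is $s_\beta v=v+2\ip v\beta\beta$. We identify $s\in S$ with $s_{\alpha_s}$ and set
$$
p_s(v):=\ip v{\alpha_s}=-v_s+\sum_{t\ne s}\ip{\alpha_s}{\alpha_t}v_t .
$$
The coefficients in the sum are non-negative, and $\ip v{v'}=\sum_sv'_sp_s(v)$.

Let $V_+:=\R_{\ge0}^S$. For $I\subset S$, let $W_I$ be the subgroup generated by $I$, and let $v_I\in V_I$ be the coordinate projection of $v$. Let $\partial I$ be the set of vertices outside $I$ adjacent to $I$, and put $I^\perp:=S\smallsetminus(I\cup\partial I)$. Until Section \ref{sec:equi}, $\|\cdot\|$ is the maximum norm. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, are positive and may change from line to line.

\subsection{Reduced vectors}

We call $v$ \emph{$I$-reduced} if $p_s(v)\ge0$ for all $s\in I$, and \emph{reduced} if it is $S$-reduced. We use the following classical facts (\cite{Bou}, \cite{Vin}).
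\begin{enumerate}
\item[(F1)] $\Phi=\Phi^+\sqcup-\Phi^+$. If $s_\beta\in W_I$, then $\beta\in W_I\alpha_s$ for some $s\in I$.
\item[(F2)] Let $v$ be $I$-reduced and $u\in W_I$. Then $uv-v\in V_+\cap V_I$. If $uv$ is also $I$-reduced, then $u$ lies in the group generated by $\{s\in I:p_s(v)=0\}$, so that $uv=v$.
\item[(F3)] A connected set $J$ is affine if and only if the radical of $B|_{V_J}$ contains a vector $n_J$ whose $J$-coordinates are all positive. In this case $n_J$ spans that radical. The group $W_J$ acts on $\mathbb E_J:=\{x\in V_J^*:x(n_J)=1\}$ as a cocompact Euclidean reflection group, with fundamental alcove $\{x:x(\alpha_s)\ge0\text{ for } s\in J\}$.
\end{enumerate}

Since $B$ is indefinite, the Perron--Frobenius theorem gives a vector $z_0$ with $(z_0)_s>0$ and $p_s(z_0)>0$ for all $s$. Avoiding countably many hyperplanes, we choose it so that
\begin{equation}\label{eq:generic}
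\ip{z_0}{\gamma+\ip\gamma\beta\beta}\ne0\quad\text{for all }\beta,\gamma\in\Phi\text{ with }|\ip\beta\gamma|<1.
\end{equation}
Let $\cO:=Wz_0$, on which $W$ acts freely by (F2). Put
$$
\ell(v):=\ip{z_0}v,\qquad \ell(w):=\ell(wz_0)=\ell(w^{-1}).
$$
Then $\ell\asymp\|\cdot\|$ on $V_+$, and hence $V_+\cap\Rad=0$. Define
$$
\cC:=\{v:Wv\subset V_+\},\qquad \cC_T:=\{v\in\cC:0<\ell(v)\le T\},\qquad\Delta:=\cC\cap\{\ell=1\}.
$$
The closed convex cone $\cC$ is $W$-invariant. It contains a neighborhood of $z_0$ by (F2).

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item We have $\ell(w)\asymp\|w\|$. In particular, $\ell$ is proper on $W$.
\item For $z\in\cC$ and $\eps>0$, the $W_I$-orbit of $z+\eps z_0$ contains an $I$-reduced vector.
\item If $x,y\in\cC$, then $\ip xy\ge0$. If equality holds, then $\ip x\beta\ip y\beta\ge0$ for every root $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $v$ we have $wz_0\pm wv\in V_+$, which gives (1). By (1), $\ell$ attains its minimum on the orbit in (2), and a minimizer is $I$-reduced. A reduced vector pairs non-negatively with $V_+$, so (2) gives $\ip{x+\eps z_0}y\ge0$. Let $\eps\to0$. The last claim follows from $0\le\ip{s_\beta x}y=\ip xy+2\ip x\beta\ip y\beta$.
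\end{proof}

\subsection{A collar lemma}

Put $\kappa:=\ip{z_0}{z_0}/\min_s(z_0)_s^2$. Let $\cX$ be the set of filling vectors $v$ such that $\ip vv\le\kappa\,(wv)_s^2$ for all $w$ and $s$. It is invariant under $W$ and under dilations, and it contains $\cO$ and $\Lambda$.

\begin{lemma}\label{lem:collar}
If $I\subsetneq S$ and $v\in\cX$ is $I$-reduced, then $\|v_I\|\lesssim\|v_{\partial I}\|$.
\end{lemma}

\begin{proof}
Let $\emptyset\ne I'\subset I$. Put $m:=\min_{s\in I'}v_s$ and $M:=\|v_{\partial I'}\|>0$. Choose $v'\in W_{I'^\perp}v$ with $\ell(v')\le\ell(v)$ and with $\ell(v')$ within $\eps$ of its infimum on this orbit. Then $p_s(v')\ge-C\eps$ for $s\in I'^\perp$. Since $v'-v\in V_{I'^\perp}$, we also have $p_s(v')\ge0$ on $I'$ and $p_s(v')\ge cm-M$ on $\partial I'$. Therefore
$$
\kappa M^2\ge\ip vv=\sum_sv_s'p_s(v')\ge cmM-|S|M^2-C\eps\,\ell(v).
$$
Letting $\eps\to0$ gives $m\lesssim M$.

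Now take for $I'$ the indices of the $k$ largest coordinates of $v_I$. We find that the $k$-th largest is at most a constant times the maximum of $\|v_{\partial I}\|$ and the next largest, if there is one. The lemma follows by induction.
\end{proof}

\subsection{Affine subsets}

Let $J$ be affine, and choose an origin of $\mathbb E_J$ in the alcove. For filling $v$, define its \emph{level} and its \emph{position} by
$$
e_J(v):=\ip v{n_J}\asymp\|v_{\partial J}\|,\qquad x_J(v):=\frac{\ip v\cdot|_{V_J}}{e_J(v)}\in\mathbb E_J .
$$
The level is $W_J$-invariant and the position is $W_J$-equivariant. By (F2) and (F3), the orbit $W_Jv$ contains a unique $J$-reduced vector $\bar v$, and $x_J$ is injective on this orbit.

\begin{lemma}\label{lem:affine}
With $e=e_J(v)$, we have $e+\|v-\bar v\|\asymp e\,(1+|x_J(v)|^2)$.
\end{lemma}

\begin{proof}
Write $v-\bar v=d+tn_J$, with $d$ in a fixed complement of $\R n_J$ in $V_J$. The form $B$ is positive definite on this complement. So $\|d\|\asymp e\rho$, where $\rho:=|x_J(v)-x_J(\bar v)|$. The equality $\ip vv=\ip{\bar v}{\bar v}$ reads
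$$2et=B(d,d)-2e\,x_J(\bar v)(d).$$
As $x_J(\bar v)$ is bounded, $\|v-\bar v\|\asymp\|d\|+|t|\asymp e(\rho+\rho^2)$.
\end{proof}

The next lemma shows that affine subsets play the role of cusps.

\begin{lemma}\label{lem:cusp}
For each $R>0$ there is $C>0$ with the following property. Let $z\in V_+$ satisfy $|z_sp_s(z)|\le R$ for all $s$. Then there is a possibly empty set $J\subset S$, whose components $J_1,\dots,J_k$ are affine, such that
$$
z_s>R\ \text{ for } s\in J,\qquad z_s\le C\ \text{ for } s\notin J,\qquad\|z_{J_i}\|\,\|z_{\partial J_i}\|\le C\ \text{ for all } i.
$$
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $C\to\infty$. Pass to a subsequence along which each coordinate is bounded or tends to infinity, and let $J$ index the latter ones.

Let $J_i$ be a component of $J$. For $s\in J_i$, the numbers $p_s(z_{J_i})=p_s(z)-p_s(z_{\partial J_i})$ are bounded. So $z_{J_i}$ stays within bounded distance of the radical of $B|_{V_{J_i}}$, and this radical contains a positive vector. By (F3), $J_i$ is affine and the coordinates of $z_{J_i}$ are comparable to each other. For $t\in\partial J_i$ we then have $p_t(z)\gtrsim\|z_{J_i}\|$ eventually, so $z_t\|z_{J_i}\|$ is bounded. Thus the conclusion holds far along the subsequence with one fixed constant, a contradiction.
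\end{proof}

\section{Squeezing elements}\label{sec:squeeze}

The group $W$ is infinite, since otherwise $\sum_wwz_0$ would lie in $V_+\cap\Rad$. So $\ell(\beta)=\sum_s(z_0)_s\ip\beta{\alpha_s}$ is unbounded on $\Phi$, and there are roots $\beta,\gamma$ with $|\ip\beta\gamma|>1$.

For such roots we call $\varphi=s_\beta s_\gamma$ \emph{hyperbolic}. The plane $P$ spanned by $\beta$ and $\gamma$ is Lorentzian, and $\varphi$ is the identity on $P^\perp$. In $P$ it has isotropic eigenvectors $e^\pm$ with eigenvalues $\lambda^{\pm1}$, where $\lambda>1$ and
$$\lambda^{1/2}+\lambda^{-1/2}=2|\ip\beta\gamma|.$$
Iterating $\varphi^{\pm1}$ on an open subset of $\cC$ shows that we can take $e^\pm\in\cC$. We normalize $\ip{e^+}{e^-}=1$ and write
$$
v=a(v)e^++b(v)e^-+v^0,\qquad a=\ip\cdot{e^-},\quad b=\ip\cdot{e^+},\quad v^0\in P^\perp.
$$
Both $a$ and $b$ are non-negative on $\cC$.

\subsection{Strong irreducibility}

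The following is well known (compare \cite{BH}). We include a proof.

\begin{lemma}\label{lem:irred}
We have $\dim V/\Rad\ge3$. If $v,y_1,\dots,y_k\notin\Rad$, then $Wv$ spans $V$, and there is $w\in W$ with $\ip{wv}{y_i}\ne0$ for all $i$.
\end{lemma}

\begin{proof}
A Lorentzian plane does not contain three unit vectors with pairwise non-positive products. This gives the first claim. The span of $Wv$ contains some $\alpha_s$, and hence all of them, since $S$ is connected.

Suppose the last claim fails, and work in $V/\Rad$. The smallest finite union of subspaces containing $Wv$ is proper and invariant. So a finite-index normal subgroup has a minimal nonzero invariant subspace $U$ which is proper. For $s\in S$, the subspace $U\cap sU$ has codimension at most one in $U$. If $\dim U\ge2$, minimality gives $sU=U$ for all $s$, which is impossible. So $U$ is a line, and its finitely many translates span.

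Each translate is an eigenline of a power of a fixed hyperbolic element $\varphi$. Hence $\R e^+$ and $\R e^-$ are among them, and the others lie in $P^\perp$. If $p_s(e^\pm)\ne0$, then $\ip{se^\pm}{e^\pm}=2p_s(e^\pm)^2\ne0$. This forces $se^\pm\in\R e^\mp$ and $\alpha_s\in P$. Thus $P$ is $W$-invariant modulo $\Rad$, a contradiction.
\end{proof}

\subsection{Existence and non-arithmeticity}

\begin{definition}
A hyperbolic element is \emph{squeezing} if $P^\perp\cap\cC=0$.
\end{definition}

\begin{prop}\label{prop:nonarith}
Squeezing elements exist, and their eigenvalues $\lambda$ generate a dense subgroup of $\R_{>0}$.
\end{prop}

\begin{proof}
Choose a hyperbolic $\varphi=s_\beta s_\gamma$ for which the span of $F:=P^\perp\cap\cC$ has minimal dimension. Let $\zeta,\eta$ be roots with $a(\zeta)b(\eta)\ne0$. Then
\begin{equation}\label{eq:pair}
\ip{\varphi^n\zeta}{\varphi^{-n}\eta}=a(\zeta)b(\eta)\lambda^{2n}+\ip{\zeta^0}{\eta^0}+O(\lambda^{-2n}).
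\end{equation}
For large $n$ these two roots define a hyperbolic element $\varphi_n$, with data $P_n,e_n^\pm,\lambda_n,F_n$. Since $P_n\to P$, the two rays through $e_n^\pm$ converge to the two rays through $e^\pm$.

Each of $\ip\beta\cdot$ and $\ip\gamma\cdot$ takes strictly opposite signs at $e^+$ and $e^-$, and hence at $e_n^+$ and $e_n^-$. By Lemma \ref{lem:basic}(3), both vanish on $F_n$. Thus
$$F_n\subset F\cap(\varphi^n\zeta)^\perp=F\cap\zeta^\perp.$$
If $F\ne0$, Lemma \ref{lem:irred} lets us choose $\zeta$ with $F\not\subset\zeta^\perp$, contradicting minimality. So $\varphi$ is squeezing, and so is $\varphi_n$ for large $n$.

By Lemma \ref{lem:irred}, we can further choose $\zeta$ with $\zeta^0\notin\Rad$, and then $\eta$ with $\ip{\zeta^0}\eta\ne0$. By \eqref{eq:pair}, $\lambda_n^{1/2}=A\lambda^{2n}+A'+O(\lambda^{-2n})$ with $A,A'\ne0$. So the ratios $\lambda_{n+1}/(\lambda^4\lambda_n)$ tend to $1$ and are eventually different from $1$.
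\end{proof}

\subsection{Shadows}

Fix a squeezing element $\varphi$. Then $\ell\asymp a+b$ on $\cC$. Applying this to $\varphi^nv$ and optimizing over $n\in\mathbb Z$, we get
$$\|v^0\|\lesssim\sqrt{a(v)b(v)}\quad\text{for }v\in\cC.$$
For $v,v'\in\cC$, abbreviate $a=a(v)$, $a'=a(v')$, and so on. We have $\ip v{v'}=ab'+a'b+\ip{v^0}{v'^0}$. Hence there are $C_0\ge1$ and $0<r<1/(64C_0^3)$ such that
\begin{align}
\ip v{v'}&\le C_0(ab'+a'b),\label{eq:upper}\\
\ip v{v'}&\ge\tfrac12ab'\qquad\text{whenever } a'b\le r\,ab'.\label{eq:lower}
\end{align}
Define
\begin{gather*}
D:=\{v\in\cC\smallsetminus0:a(v)\ge b(v)\},\qquad D':=\{v\in\cC\smallsetminus0:a(v)\ge r\,b(v)\},\\
H_\eps:=\{h\in W:a(h^{-1}z_0)\le\eps^2\,b(h^{-1}z_0)\}.
\end{gather*}
Note that $a(h^{-1}z_0)=\ell(he^-)$ and $b(h^{-1}z_0)=\ell(he^+)$. So $\ell(he^+)\asymp\ell(h)$ on $H_1$. For $h\in H_\eps$, the cone $hD$ is the shadow, seen from $z_0$, of a long piece of the axis of $h\varphi h^{-1}$.

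\begin{lemma}\label{lem:shadow}
There is $\eps_0\in(0,r)$ such that the following hold for all $\eps\le\eps_0$, with constants independent of $\eps$.
\begin{enumerate}
\item For $h\in H_\eps$ and $v\in D'$,
$$\|hv-a(v)he^+\|\lesssim\eps\,a(v)\ell(he^+).$$
Moreover, $\ell(hv)\asymp\ell(h)\ell(v)$, and $hD'\cap\Delta$ has diameter $O(\eps)$.
\item There are $h_1,h_2,\ldots\in H_\eps$ such that the sets $h_jD$ are pairwise disjoint and the sets $h_jD'$ cover $H_\eps D$.
\item For $A\ge2$ and $T>0$, each vector lies in $hD$ for at most $C_A$ elements $h\in H_\eps$ with $T\le\ell(h)\le AT$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:upper}, for all $v\in\cC$,
\begin{equation}\label{eq:hv}
\ell(hv)\le C_0\big(a(v)\ell(he^+)+b(v)\ell(he^-)\big).
\end{equation}
Apply this to $\varphi^nv$ and optimize over $n$. This gives
$$\|hv^0\|\lesssim\sqrt{a(v)b(v)\ell(he^+)\ell(he^-)},$$
which proves the estimate. Choose $\eps_0$ so small that $\ell(hv)\ge\frac12a(v)\ell(he^+)$ on $D'$. The other claims follow.

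(2) Suppose that $h,k\in H_\eps$, that $\ell(ke^+)\ge\ell(he^+)$, and that $\xi\in hD\cap kD$. We claim that each $\xi'\in kD$ lies in $hD'$. Applying \eqref{eq:upper} to $k^{-1}\xi$ and $k^{-1}\xi'$ gives
$$\ip\xi{\xi'}\le8C_0\,\ell(\xi)\ell(\xi')/\ell(ke^+)^2.$$
If $\xi'\notin hD'$, then \eqref{eq:lower} and \eqref{eq:hv}, applied to $h^{-1}\xi$ and $h^{-1}\xi'$, give
$$\ip\xi{\xi'}\ge\ell(\xi)\ell(\xi')/\big(8C_0^2r\,\ell(he^+)^2\big).$$
This contradicts the choice of $r$ and proves the claim. Now list $H_\eps$ by increasing $\ell(he^+)$. Keep $h$ whenever $hD$ misses all shadows kept before.

(3) Let $v\in D$, and let $0\ne v'\in\cC$ satisfy $a(v')\le\eps^2b(v')$. Given $g\in W$, apply \eqref{eq:lower} to $(v,g^{-1}z_0)$ if $g^{-1}z_0\notin D'$, and to $(g^{-1}z_0,v')$ otherwise. In both cases,
$$\ell(g)\lesssim\frac{\ell(gv)}{\ell(v)}+\frac{\ell(gv')}{\ell(v')}.$$
Now let $\xi\in hD\cap kD$ with $h,k$ as in the statement. Take $g=k^{-1}h$, $v=h^{-1}\xi$ and $v'=h^{-1}z_0$. By (1), both ratios are $O(A)$. So $k^{-1}h$ lies in a finite set depending only on $A$.
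\end{proof}

Each nonzero vector of $\cC$ has a translate with $a>0$, and powers of $\varphi$ move that translate toward the ray of $e^+$. By compactness, finitely many translates of any conical neighborhood $U$ of $e^+$ in $\cC$ cover $\cC\smallsetminus0$. The same holds for $e^-$. Hence every $W$-invariant measure $m$ on $\cC$ satisfies
\begin{equation}\label{eq:ext}
m(U\cap\cC_T)\ge c_U\,m(\cC_{c_UT})\quad\text{for all }T>0.
\end{equation}
Write $H_\eps(T,A):=\{h\in H_\eps:T\le\ell(h)\le AT\}$. Combining \eqref{eq:ext} for $U=D$ with Lemma \ref{lem:shadow}(1) and (3), we obtain the \emph{insertion inequality}
\begin{equation}\label{eq:insert}
m\big(\cC_{CATT'}\cap H_\eps(T,A)D\big)\ge c_A\,\#H_\eps(T,A)\cdot m(\cC_{T'})
\end{equation}
for all $T,T'>0$.

\section{The cutting inequality and growth}\label{sec:growth}

\subsection{The cutting inequality}

For $I\subset S$ and $R>0$, let $\cF_I(R)$ be the set of pairs $(\xi,\eta)\in\cX\times\cX$ whose sum $z=\xi+\eta$ satisfies
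$$
z\text{ is $I$-reduced},\qquad\ip zz\le R,\qquad z_s\le R\ \text{ for } s\notin I.
$$

\begin{prop}[Cutting inequality]\label{prop:cut}
There is $C=C(R)$ such that, for all $\sigma$-finite $W_I$-invariant measures $m,m'$ on $\cX$,
$$(m\times m')(\cF_I(R))\le C\,m(\cC_C)\,m'(\cC_C).$$
For $L\ge C$, the part of $\cF_I(R)$ where $\ell(\xi+\eta)\ge L$ has measure at most
$$C\,m(\cC_C)\,m'\big(\{\eta\in\cC_C:\min\nolimits_s\eta_s\le C/L\}\big).$$
\end{prop}

\begin{proof}
The numbers $z_sp_s(z)$ are at least $-R^2$, and their sum is at most $R$. So Lemma \ref{lem:cusp} applies with $R+|S|R^2$ in place of $R$, and it yields a set $J\subset I$. Fix $J$, and let $E$ be the set of pairs in $\cF_I(R)$ that satisfy the conclusion of the lemma with this $J$. It suffices to bound the measure of $E$.

Let $J_1,\dots,J_k$ be the components of $J$, and put $d_i:=|J_i|-1$. The group $W_J$ is the product of the groups $W_{J_i}$. Each factor preserves the levels and positions attached to the other factors. For $(\xi,\eta)\in E$, let $\bar\xi,\bar\eta$ be the $J$-reduced representatives. Put
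$$e_i:=e_{J_i}(\xi),\qquad e_i':=e_{J_i}(\eta).$$
The coordinates of $\xi$ and $\eta$ outside $J$ are bounded. Hence the levels $e_i,e_i'$ are bounded, and so are $\bar\xi,\bar\eta$ by Lemma \ref{lem:collar}.

We first count the pairs in $E$ with given $\bar\xi,\bar\eta$. Fix $i$, and assume by symmetry that $e_i\ge e_i'$. By (F2),
$$\|(\eta-\bar\eta)_{J_i}\|\le\|z_{J_i}\|\lesssim1/e_i.$$
So Lemma \ref{lem:affine} gives $|x_{J_i}(\eta)|\lesssim(e_ie_i')^{-1/2}$. Furthermore,
$$x_{J_i}(z)=\frac{e_i\,x_{J_i}(\xi)+e_i'\,x_{J_i}(\eta)}{e_i+e_i'}$$
lies in the alcove. Once $x_{J_i}(\eta)$ is chosen, this confines $x_{J_i}(\xi)$ to a set of bounded diameter. The number of pairs is therefore
$$\lesssim\prod_i(e_ie_i')^{-d_i/2}.$$

On the other hand, Lemma \ref{lem:affine} shows that the vectors of $W_J\bar\xi$ whose positions satisfy $|x_{J_i}|\lesssim e_i^{-1/2}$ for all $i$ are bounded. Hence, for $C$ large,
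$$\#(W_J\bar\xi\cap\cC_C)\gtrsim\prod_ie_i^{-d_i/2},$$
and likewise for $\bar\eta$. We conclude that
$$
\#\big(E\cap(W_J\bar\xi\times W_J\bar\eta)\big)\lesssim\#(W_J\bar\xi\cap\cC_C)\cdot\#(W_J\bar\eta\cap\cC_C).
$$
Integrate over the $J$-reduced vectors $\bar\xi,\bar\eta$ and use the invariance of $m$ and $m'$. This proves the first claim.

If $\ell(z)\ge L$ with $L$ large, the largest coordinate of $z$ lies in some $J_i$. Then $\eta_t\lesssim1/L$ for $t\in\partial J_i$. So we may restrict $m'$ to the $W_J$-invariant set $\{\eta:\min_{t\notin J}\eta_t\le C/L\}$ before integrating.
\end{proof}

Put $N_I(T):=\#\{u\in W_I:\ell(u)\le T\}$ and $N:=N_S$.

\begin{cor}\label{cor:cut}
Let $m$ be a $\sigma$-finite $W_I$-invariant measure on the set of $v\in\cX$ with $\ip vv\le\ip{z_0}{z_0}$. For $T\ge1$,
$$
m\big(\{v\in\cC_T:v_s\le1\text{ for }s\notin I\}\big)\le C\,N_I(CT)\,m(\cC_C).
$$
\end{cor}

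\begin{proof}
For each $v$ on the left, Lemma \ref{lem:basic}(2) gives $u\in W_I$ such that $(uz_0/T,uv)\in\cF_I(R)$, with $R$ independent of $v$ and $T$. So the left side is at most $(m_0\times m)(\cF_I(R))$, where $m_0$ is the counting measure on $W_Iz_0/T$.
\end{proof}

Taking for $m$ the counting measure on $\cO/T'$, we get for $T,T'\ge1$
\begin{equation}\label{eq:sub}
\#\{v\in\cO:\ell(v)\le TT',\ v_s\le T'\text{ for }s\notin I\}\le C\,N_I(CT)\,N(CT').
\end{equation}

\subsection{Growth}

\begin{prop}\label{prop:growth}
There is $0<\delta<\infty$ such that $N(T)\asymp T^\delta$ for large $T$. For each $I\subsetneq S$, we have $N_I(T)=o(T^\delta)$.
\end{prop}

\begin{proof}
By \eqref{eq:sub} with $I=S$, the function $T\mapsto CN(C^2T)$ is submultiplicative. Fekete's lemma shows that $\delta:=\lim\log N(T)/\log T$ exists and is finite, and that $N(T)\gtrsim T^\delta$ for large $T$.

Put $n(T):=\#H_{\eps_0}(T,2)$. Applying \eqref{eq:insert} to the counting measure on $\cO$ gives $N(CTT')\ge c\,n(T)N(T')$. Iterating with $T\geq1$ fixed, we find $c\,n(T)\le(CT)^\delta$. By \eqref{eq:ext} for a neighborhood of $e^-$,
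$$N(T)\lesssim1+\sum_{1\le2^j\le CT}n(2^j)\lesssim\sum_{1\le2^j\le CT}2^{j\delta}.$$
Suppose $\delta=0$. Then $N(T)=O(\log T)$, so $W$ has linear word growth and is virtually cyclic. The line $\R e^+$ then has a finite orbit, contrary to Lemma \ref{lem:irred}. Hence $\delta>0$ and $N(T)\lesssim T^\delta$.

Now let $s\notin I$. By Lemma \ref{lem:irred}, we may conjugate $\varphi$ so that $(e^+)_s>0$. On $\cC$, the function $b$ vanishes only on the ray of $e^+$. The directions of $W_Iz_0$ accumulate only in $V_I$. So by compactness, $e^+$ has a conical neighborhood $U$ in $\cC\smallsetminus0$ such that
\begin{equation}\label{eq:U}
\ell(uv)\asymp\ell(u)\ell(v)\quad\text{and}\quad v_s\asymp\ell(v)\qquad\text{for }u\in W_I,\ v\in U.
\end{equation}
Since $(uv)_s=v_s$, only finitely many $u\in W_I$ satisfy $uU\cap U\ne\emptyset$. For each finite set $E\subset W_I$ and all large $T$, it follows from \eqref{eq:ext} that
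$$
T^\delta\gtrsim N(T)\gtrsim\sum_{u\in E}\#\big(\cO\cap U\cap\cC_{cT/\ell(u)}\big)\gtrsim T^\delta\sum_{u\in E}\ell(u)^{-\delta}.
$$
The constants do not depend on $E$. Thus $\sum_{u\in W_I}\ell(u)^{-\delta}<\infty$, which implies $N_I(T)=o(T^\delta)$.
\end{proof}

Define the rescaled counting measures
$$m_T:=T^{-\delta}\sum_{v\in\cO}\mathsf D_{v/T}.$$

\begin{cor}\label{cor:limits}
The family $\{m_T\}_{T\ge1}$ is relatively compact. Each limit as $T\to\infty$ is nonzero, $W$-invariant, and carried by $\Lambda$.
\end{cor}

\begin{proof}
Compactness and non-vanishing follow from $N(T)\asymp T^\delta$. Any limit is invariant and is supported on isotropic vectors of $\cC$. Fix $s\in S$ and $R\geq1$, and put $I=S\smallsetminus\{s\}$. By \eqref{eq:sub},
$$\limsup_{T\to\infty}m_T(\{v:\ell(v)<R,\ v_s<\eps\})\lesssim\eps^\delta N_I(CR/\eps).$$
The right side tends to $0$ with $\eps$. So the coordinate hyperplanes and their translates are null for the limit.
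\end{proof}

\section{Rigidity of invariant Radon measures}\label{sec:rigid}

In this section, $m$ is a nonzero $W$-invariant Radon measure on $V$ carried by $\Lambda$, and $\varphi$ is any squeezing element. The next two subsections adapt the two insertion arguments of \cite{CK25}.

\subsection{Concentration on guided vectors}

We call a vector \emph{guided} if it lies in $H_\eps D$ for every $\eps>0$.

\begin{prop}\label{prop:guided}
We have $m(\cC_t)\asymp t^\delta$ for $0<t\le1$, with constants depending on $m$. Moreover, $m$-almost every vector is guided.
\end{prop}

\begin{proof}
Apply Corollary \ref{cor:cut}, with $I=S$, to dilates of $m$. It gives $m(\cC_R)\lesssim T^\delta m(\cC_{CR/T})$ for all $R>0$ and $T\ge1$. This is the lower bound.

Fix $\eps\le\eps_0$. By \eqref{eq:ext} and Proposition \ref{prop:growth}, there is $A$ such that $\#H_\eps(T,A)\ge T^\delta$ for all $T\ge1$. So \eqref{eq:insert} with $T'=1/T$ gives
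$$m\big(\cC_{CA}\cap H_\eps(T,A)D\big)\ge c_A\,T^\delta\,m(\cC_{1/T}).$$
Since $m(\cC_{CA})<\infty$, the upper bound follows. Also, the left side is bounded away from zero as $T\to\infty$. Hence the set $G_\eps$ of vectors that lie in $hD$ for infinitely many $h\in H_\eps$ has positive measure. The same conclusion holds for the restriction of $m$ to any invariant set of positive measure. Therefore $WG_\eps$ is conull.

It remains to prove that $gG_\eps\subset H_{\eps'}D$ for each $g\in W$, where $\eps':=\eps/\sqrt r$. Suppose that $h\in H_\eps$ and $gh\notin H_{\eps'}$. Then \eqref{eq:lower} gives
$$
\ell(g)=\ip{(gh)^{-1}z_0}{h^{-1}z_0}\ge\tfrac12\,a((gh)^{-1}z_0)\,b(h^{-1}z_0)\ge c_\eps\,\ell(h).
$$
For fixed $g$, only finitely many $h$ satisfy this.
\end{proof}

\subsection{Quasi-invariance under scaling}

\begin{prop}\label{prop:scale}
For all large $n$ and all Borel sets $E$, we have $m(E)\le m(\lambda^nE)$.
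\end{prop}

\begin{proof}
Fix $n$ with $\lambda^{2n}r\ge1$, so that $\varphi^nD'\subset D$. By inner regularity we may assume that $E$ is compact. For $\eps\le\eps_0$, take $h_j$ as in Lemma \ref{lem:shadow}(2) and put $F_j:=h_j\varphi^nh_j^{-1}$.

The sets $F_j(h_jD')\subset h_jD$ are pairwise disjoint. For $\xi=h_jv$ with $v\in D'$, apply Lemma \ref{lem:shadow}(1) to $v$ and to $\varphi^nv$. This yields
$$\|F_j\xi-\lambda^n\xi\|\lesssim\eps\lambda^n\ell(\xi).$$
By Proposition \ref{prop:guided}, the sets $h_jD'$ cover a conull set. Hence
$$
m(E)\le\sum_jm(E\cap h_jD')=m\Big(\bigsqcup_jF_j(E\cap h_jD')\Big).
$$
The last set lies in an $O(\eps)$-neighborhood of $\lambda^nE$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of the rigidity}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Existence is Corollary \ref{cor:limits}. By ergodic decomposition, it suffices to show that the ergodic measures $m$ are homogeneous of degree $\delta$ and proportional to each other.

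Let $m$ be ergodic. By Proposition \ref{prop:scale}, $m$ has a density with respect to $m(\lambda^n\cdot)$ for all large $n$. This density is invariant, so it is constant. The numbers $t>0$ for which $m(t\,\cdot)$ is proportional to $m$ form a closed subgroup. It contains $\lambda$ for every squeezing element, so it is all of $\R_{>0}$ by Proposition \ref{prop:nonarith}. Thus $m$ is homogeneous, and its degree is $\delta$ by Proposition \ref{prop:guided}.

For a cone $E$, write $m[E]:=m(E\cap\cC_1)$. We have $m[D]>0$ by \eqref{eq:ext}. Lemma \ref{lem:shadow}(1) gives
\begin{equation}\label{eq:shadowlemma}
m[hE]\asymp\ell(h)^{-\delta}m[E]\qquad\text{for }h\in H_{\eps_0}\text{ and cones }E\subset D'.
\end{equation}
Let $m'$ be another ergodic measure, and let $E\subset\cC$ be a closed cone. Let $E^\eps$ be the cone over the $C\eps$-neighborhood of $E\cap\Delta$. Take $h_j$ as in Lemma \ref{lem:shadow}(2), and sum over those $j$ for which $h_jD'$ meets $E$:
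\begin{equation}\label{eq:compare}
m[E]\le\sum m[h_jD']\lesssim\sum m'[h_jD]\le m'[E^\eps].
\end{equation}
Letting $\eps\to0$ shows that $m\le Cm'$. By ergodicity, $m$ and $m'$ are proportional.
\end{proof}

We need two more properties of the resulting measure $\mu$.

\begin{lemma}\label{lem:null}
Almost every vector spans an extreme ray of $\cC$. For $y\notin\Rad$ and $t\in\R$, the hyperplane $\{\ip\cdot y=t\}$ is $\mu$-null.
\end{lemma}

\begin{proof}
Let $\xi$ be guided and isotropic, and write $\xi=\xi_1+\xi_2$ with $\xi_i\in\cC\smallsetminus0$. Then $\ip\xi{\xi_1}=0$. By \eqref{eq:lower}, $\xi\in hD$ implies $\xi_1\in hD'$. Lemma \ref{lem:shadow}(1) now shows that $\xi_1$ is proportional to $\xi$.

For $t\ne0$, the second claim follows from homogeneity. Suppose that $E=y^\perp\cap\cC$ has positive measure. In \eqref{eq:compare} with $m=m'=\mu$, the sum $\sum\mu[h_jD]$ stays bounded below, whereas
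$$\sum\mu[h_jD\smallsetminus E]\le\mu[E^\eps\smallsetminus E]\to0.$$
By \eqref{eq:shadowlemma}, there are $g_k\in W$ with $\mu[D\smallsetminus g_ky^\perp]\to0$. A subsequence of the hyperplanes $g_ky^\perp$ converges to a hyperplane that contains $\Rad$ and carries $\mu|_D$. So the support of $\mu$ lies in finitely many hyperplanes containing $\Rad$. This contradicts Lemma \ref{lem:irred}.
\end{proof}

\section{Equidistribution and orbit counting}\label{sec:equi}

\subsection{Convergence of counting measures}

Let
$$\cF:=\{(\xi,\eta)\in\cC\times\cC:\xi+\eta\text{ is reduced and }\ip\xi\eta\le1\}.$$
The number $(\mu\times\mu)(\cF)$ plays the role of the total Bowen--Margulis mass.

\begin{theorem}\label{thm:free}
We have $0<(\mu\times\mu)(\cF)<\infty$. If $\mu$ is normalized so that this number is $1$, then $m_T\to\mu(\cC_1)\,\mu$.
\end{theorem}

\begin{proof}
Fix $T$. By Lemma \ref{lem:null}, for almost every $\eta$ the vector $z_0/T+\eta$ is orthogonal to no root. By Lemma \ref{lem:basic}(2) and (F2), exactly one $w\in W$ makes it reduced. Using the invariance of $\mu$, we get
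\begin{align*}
(m_T\times\mu)(\cF)&=T^{-\delta}\sum_w\mu\big(\{\eta\in\cC_T:w(z_0/T+\eta)\text{ is reduced}\}\big)\\
&=T^{-\delta}\mu(\cC_T)=\mu(\cC_1).
\end{align*}

By Corollary \ref{cor:limits} and Theorem \ref{thm:unique}, any limit of $m_T$ equals $c\mu$ for some $c>0$. The set $\cF\cap\{\ell(\xi+\eta)\le L\}$ is compact. Its boundary in $\cC\times\cC$ is null for $\mu\times\mu$, by Lemma \ref{lem:null}. By Proposition \ref{prop:cut}, the rest of $\cF$ has $(m_T\times\mu)$-measure
$$\lesssim\mu\big(\{\eta\in\cC_C:\min\nolimits_s\eta_s\le C/L\}\big).$$
This bound is independent of $T$ and tends to $0$ as $L\to\infty$. Hence $c\,(\mu\times\mu)(\cF)=\mu(\cC_1)$, which proves both claims.
\end{proof}

We keep this normalization. Define a measure $\nu$ on $\Delta$ by $\nu(E):=\mu((0,1]\cdot E)$.

\begin{theorem}\label{thm:matrix}
The measures $T^{-\delta}\sum_w\mathsf D_{w/T}$ on $\End(V)$ converge to the image of $\mu\times\nu$ under the map $(\xi,\eta)\mapsto\ip\eta\cdot\,\xi$.
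\end{theorem}

\begin{proof}
These measures form a relatively compact family, supported on the closed cone $\{\pi:\pi\cC\subset\cC\}$. On this cone the maps $\pi\mapsto\pi z_0$ and $\pi\mapsto\ell\circ\pi$ are proper. Let $M$ be a limit. Its image under the first map is $\mu(\cC_1)\mu$.

So for $M$-almost every $\pi$, the vector $\xi=\pi z_0$ lies in $\Lambda$ and spans an extreme ray. As $z_0$ is interior to $\cC$, we get $\pi=x(\cdot)\,\xi$ for some $x\in V^*$ with $x(z_0)=1$. Left multiplication by $W$ preserves $M$ and does not change $x$. By Theorem \ref{thm:unique}, $M=\mu\times\sigma$ in the coordinates $(\xi,x)$, for some finite measure $\sigma$.

Finally, $\ell\circ\pi=\ell(\xi)x$ and $\ell\circ w=\ip{w^{-1}z_0}\cdot$. Applying Theorem \ref{thm:free} to the second map shows that $\sigma$ is the image of $\nu$ under $\eta\mapsto\ip\eta\cdot$.
\end{proof}

\begin{cor}\label{cor:sector}
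Let $Q\subset\cC$ be defined by finitely many inequalities $\ip\cdot y\ge0$ with $y\notin\Rad$. Let $v\in V$ satisfy $\ip\eta v\gtrsim\ell(\eta)$ for all $\eta\in Q\cap\cX$. Then
$$
T^{-\delta}\sum_{w:\ w^{-1}z_0\in Q}\mathsf D_{wv/T}\longrightarrow\Big(\int_{Q\cap\Delta}\ip\eta v^{-\delta}\,d\nu(\eta)\Big)\,\mu .
$$
\end{cor}

\begin{proof}
The condition $w^{-1}z_0\in Q$ depends only on the direction of $\ell\circ w$. It implies $\|wv\|\gtrsim\ell(wv)\gtrsim\|w\|$. So each test function on $V$ gives a bounded, compactly supported test function in Theorem \ref{thm:matrix}. Its discontinuities form a null set by Lemma \ref{lem:null}. The formula follows from the homogeneity of $\mu$.
\end{proof}

\subsection{Counting group elements and orbits}

\begin{proof}[Proof of Theorem \ref{thm:orbits}, and of Theorem \ref{thm:equi} for orbits]
A measure that is homogeneous of degree $\delta$ gives no mass to the unit sphere of any norm. So Theorem \ref{thm:matrix} implies (1).

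For (2), put $I:=\{s:p_s(v_0)=0\}\ne S$, and let $Q$ be the set of $I$-reduced vectors in $\cC$. By (F2), the stabilizer of $v_0$ is $W_I$. Each coset $wW_I$ has exactly one representative with $w^{-1}z_0\in Q$. For $\eta\in Q\cap\cX$, Lemma \ref{lem:collar} gives
$$\ip\eta{v_0}=\sum_{s\notin I}\eta_s\,p_s(v_0)\gtrsim\ell(\eta).$$
Thus Corollary \ref{cor:sector} applies. By \eqref{eq:U}, every vector of the set $U$ there has a $W_I$-translate in $Q$. So $\mu(Q)>0$, and the limit is nonzero.
\end{proof}

\section{Counting roots}\label{sec:roots}

\subsection{A parametrization of the positive roots}

For $s\in S$, put
\begin{align*}
Q_s&:=\{\eta\in\cC:p_s(\eta)>0\text{ and }\eta+p_s(\eta)\alpha_s\text{ is reduced}\},\\
\Phi_s&:=\{w\alpha_s:w^{-1}z_0\in Q_s\}.
\end{align*}

\begin{lemma}\label{lem:param}
Each positive root equals $w\alpha_s$ for exactly one pair $(w,s)$ with $w^{-1}z_0\in Q_s$. Moreover, $\mu(Q_s)>0$ for some $s$.
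\end{lemma}

\begin{proof}
Let $\beta\in\Phi^+$ and $z:=\frac12(z_0+s_\beta z_0)\in\beta^\perp$. If $w\alpha_s=\beta$, then $w^{-1}z_0\in Q_s$ if and only if $w^{-1}z$ is reduced.

By Lemma \ref{lem:basic}, $z$ has a finite stabilizer and a reduced translate $w^{-1}z$. A root $\gamma\ne\pm\beta$ orthogonal to $z$ would therefore satisfy $|\ip\beta\gamma|<1$, contradicting \eqref{eq:generic}. By (F2), the stabilizer of $w^{-1}z$ is generated by a single $s\in S$, and $w$ is unique up to replacing it with $ws$. Exactly one of these two elements sends $\alpha_s$ to $\beta$.

Now let $s_\beta s_\gamma$ be squeezing. The reflection $s_\beta$ exchanges the rays of $e^\pm$. So for $\eta\in\cC$ near $e^+$, the vector $z=\eta+s_\beta\eta$ satisfies $\ip yz\gtrsim\ell(y)$ for all $y\in\cC$. Hence it has a reduced translate $wz$. By (F1) and (F2), we can choose $w$ so that $w\beta=\pm\alpha_s$ for some $s$. Since $\ip\eta\beta\ne0$, either $w\eta$ or $sw\eta$ lies in $Q_s$. The vectors $\eta$ near $e^+$ have positive measure by \eqref{eq:ext}.
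\end{proof}

For $L>0$, put $Q_s(L):=\{\eta\in Q_s:\ell(\eta)\le Lp_s(\eta)\}$. Apart from the origin, this set is cut out of $\cC$ by the vectors $L\alpha_s-z_0$ and $\alpha_t+\ip{\alpha_s}{\alpha_t}\alpha_s$ for $t\ne s$. None of them lies in $\Rad$. By Corollary \ref{cor:sector},
\begin{equation}\label{eq:main}
T^{-\delta}\sum_{w:\ w^{-1}z_0\in Q_s(L)}\mathsf D_{w\alpha_s/T}\longrightarrow\Big(\int_{Q_s(L)\cap\Delta}p_s^{-\delta}\,d\nu\Big)\mu .
\end{equation}

\subsection{The contribution of cusps}

\begin{lemma}\label{lem:tail}
Let $L$ be large and let $\eta\in(\cO\cap Q_s)\smallsetminus Q_s(L)$. Then there is an affine set $J\ni s$ such that $\eta$ is $J^\perp$-reduced and its $J$-reduced representative $\bar\eta$ satisfies
$$\ell(\bar\eta)\asymp e_J(\eta)\lesssim p_s(\eta)/L.$$
\end{lemma}

\begin{proof}
Put $p:=p_s(\eta)$ and $z:=\eta+p\alpha_s$. Since $p$ is the value of $\ell$ at a positive root, $p\gtrsim1$. The vector $z$ is reduced and $\ip zz=\ip{z_0}{z_0}+p^2$. So Lemma \ref{lem:cusp} applies to $z/p$. It gives an affine set $J$ with
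$$\|z_J\|\gtrsim Lp\quad\text{and}\quad\|z_{\partial J}\|\lesssim p/L.$$
As $z_s\ge p$, we have $s\notin\partial J$. If $s\in J^\perp$, then $\eta$ is $J$-reduced and agrees with $z$ on $J\cup\partial J$, contrary to Lemma \ref{lem:collar}. So $s\in J$, and $\eta$ is $J^\perp$-reduced. Then $\bar\eta$ is $(J\cup J^\perp)$-reduced, and Lemma \ref{lem:collar} gives $\ell(\bar\eta)\asymp\|\eta_{\partial J}\|\asymp e_J(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}, and of Theorem \ref{thm:equi} for roots]
For affine $J$, Lemma \ref{lem:affine} gives $N_J(T)\gtrsim T^{(|J|-1)/2}$. By Proposition \ref{prop:growth},
\begin{equation}\label{eq:gap}
\delta>(|J|-1)/2.
\end{equation}
This proves the last claim of Theorem \ref{thm:roots}. We now count each $\Phi_s$ separately, for an arbitrary norm.

\medskip\noindent\textbf{Case 1: $s$ lies in no affine subset.}
By Lemma \ref{lem:tail}, the sum in \eqref{eq:main} runs over all of $\Phi_s$ once $L$ is large. Letting $L\to\infty$ gives
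\begin{equation}\label{eq:Phis}
T^{-\delta}\sum_{\beta\in\Phi_s}\mathsf D_{\beta/T}\longrightarrow c_s\mu,\qquad c_s:=\int_{Q_s\cap\Delta}p_s^{-\delta}\,d\nu<\infty .
\end{equation}

\medskip\noindent\textbf{Case 2: $\delta>1$.}
We count the vectors $\eta$ in Lemma \ref{lem:tail} with $p_s(\eta)\le T$. Fix $J$ and $\bar\eta$, and put $e:=e_J(\bar\eta)\lesssim T/L$. The position of $\eta+p_s(\eta)\alpha_s$ lies in the alcove. So $x_J(\eta)$ lies within bounded distance of a fixed segment of length $O(T/e)$, and there are $O(T/e)$ choices for $\eta$. The total number is
$$
\lesssim\sum_{v\in\cO,\ \ell(v)\le CT/L}\frac T{\ell(v)}\lesssim L^{1-\delta}\,T^\delta .
$$
Since $p_s(w^{-1}z_0)=\ell(w\alpha_s)$, this bounds the terms missing from \eqref{eq:main}. Letting $L\to\infty$ gives \eqref{eq:Phis} again, including the finiteness of $c_s$.

\medskip\noindent\textbf{Case 3: $\delta\le1$ and $s$ lies in an affine subset.}
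By \eqref{eq:gap}, each affine set containing $s$ has the form $J=\{s,t\}$. We take $n_J=\alpha_s+\alpha_t$. For a large constant $K$, put
$$Y_J:=\{\eta\in\cO:\eta\text{ is $J^\perp$-reduced and }p_s(\eta)\ge Ke_J(\eta)\}.$$

Let $\eta\in Y_J$, $p=p_s(\eta)$ and $z=\eta+p\alpha_s$. Then $p_s(z)=0$ and $p_t(z)=e_J(\eta)>0$. We have $z_s\ge p$ and $\|z_{\partial J}\|\lesssim p/K$. So the equation $p_s(z)=0$ gives $\eta_t=z_t\ge p/2$. It follows that $p_u(z)>0$ for $u\in\partial J$, and hence $Y_J\subset Q_s$.

If $J'\ne J$ is another affine set containing $s$, then $t\in\partial J'$. So $e_{J'}(\eta)\gtrsim p$ and $\eta\notin Y_{J'}$. Thus the sets $Y_J$ are pairwise disjoint. By Lemma \ref{lem:tail}, the rest of $\cO\cap Q_s$ lies in some $Q_s(L)$, and it contributes $O(T^\delta)$ roots of norm at most $T$.

Let $w^{-1}z_0$ be $J^\perp$-reduced. Write $w=\bar wu$, where $u\in W_J$ and $\bar w^{-1}z_0$ is $(J\cup J^\perp)$-reduced. The stabilizer of $n_J$ is $W_{J\cup J^\perp}$, so $v:=\bar wn_J$ runs once through $Wn_J$. As $u$ varies, $w\alpha_s$ runs once through the roots
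$$\pm\bar w\alpha_s+2kv,\qquad k\in\mathbb Z.$$
Here $\bar w\alpha_s$ and $\bar w\alpha_t$ are positive roots with sum $v$, so $\|\bar w\alpha_s\|\lesssim\|v\|$. The condition $w^{-1}z_0\in Y_J$ reads $\ell(w\alpha_s)\ge K\ell(v)$. The number of these roots with norm at most $T$ is therefore $T/\|v\|+O(1)$ if $\|v\|\le T$, and zero otherwise. Hence
$$
\#\{\beta\in\Phi_s:\|\beta\|\le T\}=T\sum_{J\ni s}\ \sum_{v\in Wn_J,\ \|v\|\le T}\frac1{\|v\|}+O(T^\delta).
$$
Theorem \ref{thm:orbits}(2) applies to $v_0=n_J$. By partial summation, each inner sum converges to a positive limit if $\delta<1$. It is asymptotic to a positive multiple of $\log T$ if $\delta=1$.

\medskip
Finally we sum over $s$. If Case 3 occurs, its terms dominate all the others. If it does not, then \eqref{eq:Phis} holds for every $s$, and $\sum_sc_s>0$ by Lemma \ref{lem:param}. Rescaling each $\Phi_s$ by a positive number changes only the constants.
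\end{proof}

\end{document}
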